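\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\def\Rr{\mathbb{R}}\def\Zz{\mathbb{Z}}
\def\PPP{\mathcal{P}}\def\LL{\mathcal{L}}\def\MM{\mathcal{M}}
\def\RR{\mathcal{R}}\def\KK{\mathcal{K}}\def\EE{\mathcal{E}}
\def\II{\mathcal{I}}\def\cA{\mathcal{A}}\def\cH{\mathcal{H}}\def\cC{\mathcal{C}}
\def\kk{\mathbf{k}}\def\dd{\,\mathrm{d}}\def\ee{\mathrm{e}}\def\ii{\mathrm{i}}
\def\card{\mathrm{card}}\def\la{\lessapprox}\def\ga{\gtrapprox}
\newcommand{\jb}[1]{\langle#1\rangle}

\title{An almost sharp $L^1$ lower bound for half-space discrepancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $B$ be a convex polytope in $\Rr^d$, $d\ge2$, or any convex body in $\Rr^2$, and let $H_{\sigma,r}=\{t:t\cdot\sigma\le r\}$. We show that every distribution $\PPP$ of $N\ge16$ points in $B$ satisfies
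\[
\int_{\Sigma_{d-1}}\int_0^\infty\bigl|\card(\PPP\cap H_{\sigma,r})-N|B|^{-1}|B\cap H_{\sigma,r}|\bigr|\dd r\dd\sigma
\ge c_B\frac{(\log N)^d}{(\log\log N)^{5d+6}}.
\]
Hence the powers of $\log N$ in the upper bounds of Beck and Chen and of Chen and Travaglini are best possible.
\end{abstract}

\maketitle

\section{Introduction}

Let $\PPP$ be a distribution of $N$ points in a convex body $B\subset\Rr^d$, $d\ge2$. For a unit vector $\sigma\in\Sigma_{d-1}$ and $r\in\Rr$, put $H_{\sigma,r}=\{t:t\cdot\sigma\le r\}$ and
\[
D_\PPP(\sigma,r)=\card(\PPP\cap H_{\sigma,r})-N|B|^{-1}|B\cap H_{\sigma,r}|.
\]
The question of how small $D_\PPP$ can be goes back to Roth. For the disc, Beck \cite{Be} showed that its supremum grows like a power of $N$. Alexander \cite{Al} obtained the lower bound $cN^{1/4}$ for its $L^2$ norm, and Matou\v{s}ek \cite{Ma} attained this order in the supremum norm.

The norm $\|D_\PPP\|_1=\int_{\Sigma_{d-1}}\int_0^\infty|D_\PPP|\dd r\dd\sigma$ can be far smaller. For every planar convex body and every $N\ge2$, Beck and Chen \cite{BC} found $\PPP$ with
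\begin{equation}\label{BC}
\|D_\PPP\|_1\le c_B(\log N)^2.
\end{equation}
For the cube $[-1,1]^d$, with $N$ the $d$-th power of an odd integer, Chen and Travaglini \cite{CT} found $\PPP$ with
\begin{equation}\label{CT}
\sup_{r\ge0}\int_{\Sigma_{d-1}}|D_\PPP(\sigma,r)|\dd\sigma\le c_d(\log N)^d.
\end{equation}
They note that no $L^1$ lower bound was known, and we know of none published since. The quantity $\|D_\PPP\|_1/N$ is a multiple of a sliced Wasserstein distance, and \eqref{CT} has recently been used in that setting in \cite{NS}.

Several ideas below are borrowed. Outer functions were used to add up $L^1$ contributions by McGehee, Pigno and Smith \cite{MPS}, and Freiman's theorem was applied to an $L^1$ problem by Green and Sanders \cite{GS}. The affine group and its commutators appear in work of Elekes \cite{El} and Helfgott \cite{He}, and we use Kaufman's counting argument for projections \cite{Ka}. We rely on theorems of Tao \cite{Ta} and Sanders \cite{Sa}, stated where they are needed.

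\section{Main Results}

We determine the power of the logarithm in both problems.

\begin{theorem}\label{T1}
Let $B$ be a convex polytope in $\Rr^d$, $d\ge2$, or a convex body in $\Rr^2$. Every distribution $\PPP$ of $N\ge16$ points in $B$ satisfies
\[
\|D_\PPP\|_1\ge c_B\frac{(\log N)^d}{(\log\log N)^{5d+6}}.
\]
\end{theorem}

For the cube, $D_\PPP$ vanishes when $r>\sqrt d$, so the same lower bound holds for the left hand side of \eqref{CT}. Thus the optimal orders in \eqref{BC} and \eqref{CT} are $(\log N)^{2+o(1)}$ and $(\log N)^{d+o(1)}$.

\begin{remark}
We expect that the factor involving $\log\log N$ can be removed, but we do not prove this.
\end{remark}

Theorem~\ref{T1} is a consequence of a local statement. Put $n=d-1$, $p=d+1$, $\gamma=1/(200d)$ and $\jb x=(1+|x|^2)^{1/2}$. Write $t=(y,z)\in\Rr^n\times\Rr$, and for $x=(a,b)\in\Rr^n\times\Rr$ let $H_x=\{z\le a\cdot y+b\}$.

\begin{theorem}\label{T2}
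Let $N$ be a large real number, and let $B\subset[0,\infty)^n\times\Rr$ be a measurable set containing
\[
\mathcal W=\{|z|\le1,\ y_1\ge N^{-\gamma},\ y_i\le y_{i+1}/\log N\ (i<n),\ y_n\le1/\log N\}.
\]
Let $\mu$ be the counting measure of $N|B|\le N^2$ points of $B$. Put $\Delta=\mu-N1_B\dd t$ and $D(x)=\Delta(H_x)$. Then
\[
Z\overset{\mathrm{def}}{=}\int_{\Rr^d}|D(x)|\jb x^{-p}\dd x\ge c_d\frac{(\log N)^d}{(\log\log N)^{5d+6}}.
\]
\end{theorem}

Section~\ref{S3} collects some tools and deduces Theorem~\ref{T1}. In Section~\ref{S4} we find about $(\log N)^d$ families of boxes in $x$-space, each carrying a fixed amount of the mass of $|D|$. It remains to show that they do not all carry the same mass. Section~\ref{S5} sorts their overlaps into three cases and settles two. The third occupies Sections \ref{S6}--\ref{S8}.

\section{Radon Transform and Frames}\label{S3}

Let $\LL=\log N$, and let $M$ be a power of $2$ with $\log M=(\log\LL)^5+O(1)$. We write $U\lesssim V$ for $U\le CV$, $U\la V$ for $U\le\LL^CV$, and $U\approx V$ for $U\la V\la U$. Constants never depend on $N$, and are fixed in order of appearance. Any positive power of $M$ exceeds any power of $\LL$.

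A \emph{bump} is a fixed compactly supported function of Gevrey class $2$, so that its Fourier transform decays like $\exp(-c|\xi|^{1/2})$. Our measures have mass $N^{O(1)}$. For kernels built from bumps, tails beyond $\LL^3$ times the natural scale therefore contribute $O(N^{-A})$ for every $A$. Such terms are called \emph{negligible} and are suppressed. We write $f^*(t)=\sup_{|s|\le C}|f(t+s)|$, and recall that $\|f^*\|_q\lesssim\|f\|_q$ if $f$ has spectrum in a fixed ball.

Let $\RR\phi(a,b)=\int\phi(y,b+a\cdot y)\dd y$ and $\KK\phi=-(2\pi)^{-n}\RR(|\partial_z|^n\partial_z\phi)$. Radon inversion and an integration by parts give
\begin{equation}\label{inv}
\int\phi\dd\Delta=\int D\,\KK\phi\dd x.
\end{equation}
Call $\phi$ \emph{banded} if its frequencies $\lambda$ in the last variable satisfy $c\le|\lambda|\le C$. Then $\|\RR\phi\|_2\lesssim\|\phi\|_2$ by Plancherel's theorem. Suppose also that $\phi$ is supported in $|y|\lesssim1$. Write $\phi$ as its own convolution in $z$ with a banded kernel, and split dyadically by distance from a hyperplane. For every cube $q$ of side $R\ge1$, this gives
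\begin{equation}\label{loc}
\int_q|\RR\phi|^2\dd x\lesssim R\|\phi\|_\infty^2.
\end{equation}
If $\chi$ is a bump, $\psi$ is a fixed banded Schwartz function and the points $x=(a,b)$ are $1$-separated, then duality gives
\begin{equation}\label{syn}
\Bigl\|\sum_xc_x\chi(y)\psi(z-a\cdot y-b)\Bigr\|_2^2\lesssim\sum_x|c_x|^2.
\end{equation}

A \emph{frame} is an invertible affine map $\Phi$, with linear part $\Phi'$. Put $Z(\Phi)=\int|\Delta(\Phi H_x)|\jb x^{-p}\dd x$. As $\Delta$ has total mass zero, a change of variables shows that
\begin{equation}\label{Zf}
Z(\Phi)=\frac{|\det\Phi'|}2\int_{\Sigma_{d-1}}\int_\Rr\frac{|\Delta(H_{\sigma,r})|\dd r\dd\sigma}{(|\Phi'^T\sigma|^2+(r-\sigma\cdot\Phi(0))^2)^{p/2}}.
\end{equation}
For a cube $q$, let $Z(q)$ refer to the homothety taking $[-1,1]^d$ to $q$.

\begin{lemma}\label{L1}
\textup{(i)} If $\phi$ and its derivatives are $O(\jb t^{-10d})$, then $|\int\phi\circ\Phi^{-1}\dd\Delta|\lesssim Z(\Phi)$.

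\textup{(ii)} Let $\Phi(y,z)=(y',hz+a^0\cdot y'+b^0)$, where $y_i'=y_i^0+\ell_iy_i$, $|y^0|\le1$, $0<\ell_i\le1$ and $0<h\le\min\ell_i^d$. The mean of $Z(\Phi)$ over $(a^0,b^0)\in[-1,1]^d$ is $O(Z)$.

\textup{(iii)} Let $q$ range over the subcubes of side $\rho$ of a cube $q_0$ of side $\ell$. Then $Z(q)\lesssim(\ell/\rho)Z(q_0)$, and the mean of $Z(q)$ is $O(Z(q_0))$.
\end{lemma}

\begin{proof}
The function $\RR\phi(a,\cdot)$ is $\jb a^{-1}$ times the dilate by $\jb a$ of a projection of $\phi$. The operator $|\partial|^n\partial$ maps that projection to $O(\jb r^{-p})$. So $\KK\phi=O(\jb x^{-p})$, and (i) follows from \eqref{inv}. In (ii), $Z(\Phi)$ is the convolution of $|D|$ with
\[
h^{-d}\ell_1\cdots\ell_n\jb{h^{-1}(\ell_1a_1,\ldots,\ell_na_n,b+a\cdot y^0)}^{-p},
\]
which has integral $O(1)$ and is $O(|x|^{-p})$. Part (iii) follows by comparing the weights in \eqref{Zf}.
\end{proof}

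\begin{proof}[Deduction of Theorem~\ref{T1}]
Since $\|D_\PPP\|_1\ge c_B$ trivially, we may take $N$ large. Let $B$ be a polytope, and choose faces $F_1\subset\cdots\subset F_d=B$ with $\dim F_j=j$. Let $y_i$ be an affine function, non-negative on $B$, which vanishes in $B$ exactly on $F_{d-i}$. Let $z$ be an affine coordinate mapping $F_1$ onto $[-2,2]$. If $v_j$ is relatively interior to $F_{d-j+1}$, then $y_i(v_j)>0$ precisely when $j\le i$. Solving this triangular system expresses each point of $\mathcal W$ as a convex combination of the $v_j$ and a point of $F_1$. So Theorem~\ref{T2} applies, and $Z\lesssim\|D_\PPP\|_1$ by \eqref{Zf}.

For a planar body, write an arc of the boundary as $y=\varphi(z)$, with $\varphi$ convex and Lipschitz and $B$ above it. Put $\rho=N^{-3\gamma/4}$, and for small $z_0,a_0$ let
\[
\Phi(y,z)=(\varphi(z_0),z_0)+y(1,a_0)+\rho z(\varphi'(z_0),1).
\]
Then $\Phi^{-1}B\subset\{y\ge0\}$. For at least half of the $z_0$, the oscillation of $\varphi'$ on $[z_0-2\rho,z_0+2\rho]$ is $O(\rho)$, so the arc there is within $O(\rho^2)$ of its tangent. This and the Lipschitz bound give $\Phi^{-1}B\supset\mathcal W$. Theorem~\ref{T2}, with density comparable to $N\rho$, then bounds $Z(\Phi)$ from below. The weight in \eqref{Zf} is $O(\rho(\rho+|\sigma\cdot(1,a_0)|+|r-\sigma\cdot\Phi(0)|)^{-3})$, whose integral over $(z_0,a_0)$ is $O(1)$. Hence the mean of $Z(\Phi)$ is $O(\|D_\PPP\|_1)$.
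\end{proof}

From now on we prove Theorem~\ref{T2}, and may assume that $Z\le\LL^d$.

\section{Active Boxes}\label{S4}

Consider parameters $\kk=(\delta_1,\ldots,\delta_n,\epsilon)$, where
\[
N^{-\gamma/2}\le\delta_1<\cdots<\delta_n<1,\qquad\epsilon=2^j\epsilon_0,\qquad N^{-9/10}\le\epsilon_0\le N^{-9/10+\gamma}.
\]
Here the $\delta_i$ and $\epsilon_0$ are integer powers of $M$, and $j$ is an integer with $2^j\approx1$. Put $T=N\epsilon\delta_1\cdots\delta_n$ and $P=(N\epsilon^p)^{-1}$. We shall choose a power of two $L\approx T^{1/n}$, so that $N^{1/(20n)}\le L\le N^{1/9}$. Lemma~\ref{L1}(ii) applies whenever $\delta_i/L\le\ell_i\le1$ and $h\le ML\epsilon$.

The \emph{rescaled coordinates} measure $y_i,z,a_i,b$ in units $\delta_i,\epsilon,\epsilon/\delta_i,\epsilon$. In these coordinates we put $\nu=\mu/T$, and also divide $\Delta$ and $D$ by $T$. The cube $[-\frac12,\frac12]^d$ in $x$-space becomes a box $\Omega$ of volume $PT$, and $\int|D|\dd x$ is multiplied by $P$. The function $\MM=|D|*\jb\cdot^{-p}$ satisfies $\int_\Omega\MM\lesssim ZP$ by Lemma~\ref{L1}(ii).

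Below, $\psi,\psi_1,\psi_2$ have the form $\int\beta(\lambda)\ee^{-\ii\lambda u}\dd\lambda$ with $\beta$ a bump supported in $(0,\infty)$, and we call $\beta$ the symbol. Let $\chi\ge0$ be a bump supported in $[\frac12,4]^n$ and equal to $1$ on $[\frac34,3]^n$. Put
\[
X(x)=\int\chi(y)\psi_1(z-a\cdot y-b)\dd\Delta=\int D(x+v)\Psi(v)\dd v,\qquad\Psi=\KK(\chi\otimes\psi_1).
\]
We take the symbol of $\psi_1$ to be a suitable multiple of $1/\lambda$ on $[\frac12,4]$. Convolution with $\Psi$ then fixes each wave $\ee^{-\ii\lambda(b+a\cdot y)}$ with $\lambda\in[\frac12,4]$ and $\chi(y)=1$. For $x\in\Omega$ the Lebesgue part of $\Delta$ contributes negligibly to $X$, because $B\supset\mathcal W$.

\begin{lemma}\label{L2}
There is a set $\II$ of $\gtrsim\LL^d/(\log\LL)^{5d+1}$ parameters with a common $j$, and for each of them a set $\EE\subset\Omega$ such that

\textup{(i)} $\int_\EE|X|\gtrsim P$, and $1\la|X|\lesssim\MM\la1$ on $\EE$;

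\textup{(ii)} $\EE$ meets $\la P$ unit grid cubes, and $\la R$ of them in any cube of side $R\in[1,L]$.
\end{lemma}

\begin{proof}
Fix the $\delta_i$ and $\epsilon_0$, and put $T_0=N\epsilon_0\delta_1\cdots\delta_n$. Let $\phi_0,\eta\ge0$ be non-zero bumps. In the original coordinates consider
\begin{equation}\label{cell}
\int\phi_0\bigl((L(y_i-y_i^0)/\delta_i)_{i\le n}\bigr)\,\eta\bigl((z-a^0\cdot y-b^0)/\epsilon_0\bigr)\dd\Delta,
\end{equation}
with $y^0$ and $x^0=(a^0,b^0)$ uniformly distributed in $\prod[\delta_i,2\delta_i]$ and $[-\frac18,\frac18]^d$. By Lemma~\ref{L1}(i), the box $\prod[0,3\delta_i]\times[-1,1]$ contains $O(N\delta_1\cdots\delta_n)$ points. So the support of the integrand contains $O(T_0/L^n)$ points on average. Choose $L$ so that $T_0/L^n$ is comparable to a small constant. The support then contains no point with probability at least $\frac12$, and the mean modulus of \eqref{cell} is $\gtrsim1$.

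A Littlewood--Paley decomposition gives $\eta=\mathrm{Re}\sum_j\kappa_j*\psi(2^{-j}\cdot)$, with $\|\kappa_j\|_1\lesssim2^{-|j|}$ and the symbol of $\psi$ supported in $[\frac12,4]$. By Lemma~\ref{L1}, the terms with $|j|>j_0=C\log\LL$ contribute $O(2^{-j_0}Z)$; those with $j>j_0$ are treated together as one test function of height $2^{-j_0}$. So for some $|j|\le j_0$ the mean is still $\gtrsim1$ when $\eta$ is replaced by $\psi(2^{-j}\cdot)$ and $x^0$ ranges over $[-\frac14,\frac14]^d$. Taking the most frequent $j$ gives $\II$.

Now rescale. By \eqref{inv}, for a suitable unimodular $\vartheta$ we have $\int DG\gtrsim P$, where
\[
G(x)=\int_{[1,2]^n}\int_{\Omega/2}\vartheta(y^0,x^0)L^{-n}k\Bigl(\frac{a-a^0}L,\,b-b^0+(a-a^0)\cdot y^0\Bigr)\dd x^0\dd y^0
\]
and $k=\KK(\phi_0\otimes\psi)$. The function $G$ is bounded, is negligible outside $\Omega$, and equals $G*\Psi$. Hence $\int_\Omega|X||G|\gtrsim P$.

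Moreover $G(a,b)=\RR h_a(a,b)$, where $h_a(y^0,z)$ and its derivatives $(L\partial_a)^\beta h_a$ are bounded and banded. Sobolev's inequality in the parameter $a/L$ and \eqref{loc} give $\int_q|G|^2\lesssim R$ for cubes of side $R\le L$. In particular $\int|G|^2\la P$. Since $\nabla G$ is bounded, the set $\{|G|\ge\LL^{-C}\}$ satisfies (ii). For large $C$ the integral of $|X|$ over this set is $\gtrsim P$.

To discard large values, put
\[
Y_\rho(x)=\int\chi(y)\rho^{-1}\jb{(z-a\cdot y-b)/\rho}^{-10d}\dd\nu,
\]
so that $|X|\lesssim Y_1$. Let $Q$ be a large power of $\LL$ and $\rho=cQ$. Suppose that $Y_1>Q$ somewhere on a $b$-interval of length $\rho$. For small $c$, on the whole interval $Y_\rho$ exceeds twice the corresponding Lebesgue integral, and $\int Y_1\dd b\lesssim\int Y_\rho\dd b$ there. Lemma~\ref{L1} now gives $\int_{\Omega\cap\{Y_1>Q\}}Y_1\lesssim ZP/Q$. After removing this set we can also remove, at cost $o(P)$, the points where $\MM>\LL^{C}$ or $|X|<\LL^{-C}$, with a larger $C$.
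\end{proof}

The next lemma exploits the fact that $B$ lies in an orthant.

\begin{lemma}\label{L3}
In rescaled coordinates, for sets $A_1\subset\Rr^n$ and $A_2\subset\Rr$ of measure at most $1$,
\[
|X(x)|\lesssim\int_{a'\notin A_1,\ b'\notin A_2}\frac{|D(x')|\dd x'}{\jb{x'-x}^{p+1}}+(|A_1|+|A_2|^{1/3})(1+\MM(x)).
\]
\end{lemma}

\begin{proof}
Let $\mathbf 1=(1,\ldots,1)$, and let the symbol of $\psi_2$ equal $1$ on the support of that of $\psi_1$. Fourier inversion in the variables $(\lambda y,\lambda)$ shows that $X$ is the convolution of a Schwartz function with
\[
U(a,b)=\int\psi_2(z-(a+\ii\mathbf 1)\cdot y-b)\dd\Delta.
\]
It suffices to prove the inequality for $U$ at $x=0$. We may assume that $|A_2|>0$.

Let $\Upsilon$ be the outer function in the lower half-plane with modulus $\exp(-|A_2|^{-1/6})$ on $A_2$ and $1$ elsewhere. The $L^2$ bound for the Hilbert transform gives $\|\Upsilon-1\|_2\lesssim|A_2|^{1/3}$. Let $\Gamma$ be the primitive of $\psi_2'\Upsilon$ that vanishes at infinity, and put $u(\zeta)=\int\Gamma(z-\zeta\cdot y)\dd\Delta$. Since $y_i\ge0$ on $B$, this is bounded and holomorphic for $\mathrm{Im}\,\zeta_i>0$. For real $a$,
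\[
u(a)=-\int D(a,b)\psi_2'(b)\Upsilon(b)\dd b.
\]

The function $\psi_2'(\Upsilon-1)$ has frequencies $\lambda\ge c$ only. Apply to it a smoothly truncated multiplier $\lambda^{-1}\ee^{-\lambda s}$. The Cauchy--Schwarz inequality gives
\[
|(\Gamma-\psi_2)(z-\ii s)|\lesssim\|\Upsilon-1\|_2\,\ee^{-cs}\jb z^{-10d},\qquad s\ge0.
\]
By Lemma~\ref{L1}(i) and the positivity of $\nu$, we have $\int\jb t^{-10d}\dd|\Delta|\lesssim1+\MM(0)$. Hence $|u(\ii\mathbf 1)-U(0)|\lesssim|A_2|^{1/3}(1+\MM(0))$.

Finally, $|u(\zeta)\prod(\zeta_i+\ii)^{-p-1}|^{1/2}$ is majorized by its Poisson integral. Split that integral at $A_1$ and apply the Cauchy--Schwarz inequality to each part:
\[
|u(\ii\mathbf 1)|\lesssim\int_{a\notin A_1}|u(a)|\jb a^{-p-1}\dd a+|A_1|\MM(0).
\]
The values $b\in A_2$ contribute $O(|A_2|^{1/3}\MM(0))$ to the last integral.
\end{proof}

Let $s_0\approx1$ be a sufficiently large power of two. For each $\kk\in\II$, partition $x$-space into \emph{boxes} that are cubes of side $s_0$ in the rescaled coordinates. Translate all these grids by one random vector. In each coordinate, the intervals of two grids are then nested, with ratio a power of $M$.

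Let $I^\circ$ consist of the points of a box $I$ at rescaled distance at least $s_0^{1/2}$ from its boundary. Give $I$ the \emph{weight} $W(I)=P^{-1}\int_{\EE\cap I^\circ}|X|$, and let $E_\kk$ be the family of boxes with $W(I)\ge\LL^{-C}/P$. For large $C$ and some translation, Lemma~\ref{L2} gives
\begin{equation}\label{wt}
\sum_{\kk\in\II}\sum_{I\in E_\kk}W(I)\gtrsim|\II|,\qquad W(I)\approx1/P,\qquad|E_\kk|\la P,
\end{equation}
\begin{equation}\label{car}
\text{a cube of side $R\le L/s_0$ boxes contains $\la R$ members of $E_\kk$.}
\end{equation}
Suppose that $\tilde I$ arises from $I\in E_\kk$ by removing all points with $a\in A_1$ or $b\in A_2$. Suppose that $A_1,A_2$ have relative measure at most $\LL^{-A_0}$ in the two projections of $I$, where $A_0$ is a large constant. In Lemma~\ref{L3}, for $x\in\EE\cap I^\circ$, the last term and the integral outside $I$ are $o(|X(x)|)$. Integrating over these $x$ gives, in the original coordinates,
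\begin{equation}\label{mass}
\int_{\tilde I}|D|\dd x\gtrsim W(I).
\end{equation}

\section{Overlapping Boxes}\label{S5}

Fix $\kk$ and $i\le n$. An $R\times K$ \emph{block} is a grid rectangle of $R$ boxes in the direction $a_i$, $K$ boxes in the direction $b$, and one box in every other direction. Here $R$ and $K$ are non-negative integer powers of $M$. Put $A=A_0+d+1$. The block is an \emph{$i$-fan} if $\max(M,K^p)\le R\le N^{2\gamma}$ and it contains at least $\LL^{-A}R$ members of $E_\kk$.

We call $K\ge M$ an \emph{$i$-scale} of $I\in E_\kk$ if the $K^p\times K$ block containing $I$ is an $i$-fan. This scale is \emph{flat} if the $K^p\times K/M$ block containing $I$ holds at least $K^pM^{-1/2}$ members of $E_\kk$, and \emph{rough} otherwise. Put $m_0=2(\log\LL)^4+2$. The following lemma is proved in Section~\ref{S8}.

\begin{lemma}\label{L4}
Let $C$ be fixed and $N$ large. For any $\kk$, $i$ and $K$, fewer than $\LL^{-C}P$ boxes of $E_\kk$ have both $K$ as an $i$-scale and more than $m_0$ rough $i$-scales $K'$ with $K'^p\le K$.
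\end{lemma}

\begin{proof}[Proof of Theorem~\ref{T2}]
We discard three kinds of boxes, of total weight $o(|\II|)$. All counts continue to refer to the full families $E_\kk$.

First, discard the exceptional boxes of Lemma~\ref{L4}, for all $\kk,i,K$.

Second, discard the boxes lying in fans of two different directions. To count these, fix shapes $R\times K$ and $R'\times K'$ with $R'\le R$. By \eqref{car}, a fan of the first shape meets $\la R/R'$ fans of the second, each in at most $K'\le R'/M$ boxes. There are $\la P/R$ fans of the first shape, so we lose $\la P/M$ boxes of $E_\kk$ in all.

Third, for each pair $\kk\ne\kk'$, consider the grid rectangles $J$ whose sides are the larger of the corresponding sides for $\kk$ and $\kk'$. If the weight of one family in $J$ is less than $\LL^{-C}$ times that of the other, with $C$ large, discard the lighter one in $J$.

Now choose $i$ so that the surviving boxes lying in no fan of another direction have weight $\gtrsim|\II|$, and keep only these.

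Let $I\in E_\kk$ and $I'\in E_{\kk'}$ be intersecting survivors, with $\kk\ne\kk'$ and $K=\epsilon/\epsilon'\ge1$. The rectangle $J$ containing them has sides $R_1,\ldots,R_n,1$ in units of $I$, and $R_1',\ldots,R_n',K$ in units of $I'$, where $\min(R_l,R_l')=1$. Let it contain $N_J$ members of $E_\kk$ and $N_J'$ members of $E_{\kk'}$. By \eqref{wt} and the third deletion, $N_J'\approx K^pN_J$.

\textsc{Case A}. We have $N_J'\le\LL^{-A}\prod R_l'$ or $N_J\le\LL^{-A}\prod R_l$.

Under the first alternative, the $a$-projections of the members of $E_{\kk'}$ in $J$ cover a proportion at most $\LL^{-A}$ of that of $I$. Remove the corresponding points from $I$. Under the second, treat $I'$ in the same way.

Suppose that Case A fails. By \eqref{car}, $N_J\la\max R_l$ and $N_J'\la\max(R_l',K)$, while $N_J'\ga K^p$. All sides are powers of $M$. So at most one $R_l$ and at most one $R_l'$ exceed $1$, and $\max R_l'=K^p\max R_l$. If some $R_l>1$, then $I$ and $I'$ lie in fans of different directions, which is excluded. Hence $I'\subset I$, and $I$ is a $K^p\times K$ fan for $E_{\kk'}$. Thus $K$ is an $i$-scale of $I'$.

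\textsc{Case B}. The scale $K$ is flat.

By \eqref{car}, only $\la M^{1/2}$ of the $M$ blocks of shape $K^p\times K/M$ in $I$ hold $K^pM^{-1/2}$ members of $E_{\kk'}$. Remove all of these from $I$.

\textsc{Case C}. The scale $K$ is rough.

Let $\tilde I$ be what remains of $I$ after all removals. Since $|\II|\le\LL^d$, the bound \eqref{mass} holds. Two of these sets can meet only in Case C.

Suppose that a point lies in $\tilde I_1,\ldots,\tilde I_m$, with $\epsilon_1<\cdots<\epsilon_m$. Then $\epsilon_l/\epsilon_k$ is a rough scale of $I_k$ for all $l>k$. By the first deletion, $(\epsilon_l/\epsilon_k)^p>\epsilon_m/\epsilon_k$ whenever $l>k+m_0$. So $\log(\epsilon_m/\epsilon_k)$ shrinks by a factor $1-1/p$ every $O(m_0)$ steps, and $m\lesssim m_0\log\LL$. Summing \eqref{mass} gives $Z\gtrsim|\II|/(\log\LL)^5$, as required.
\end{proof}

\begin{remark}
A box with many rough scales lies on a fan resembling the graph of a Weierstrass function. We shall see that fans have additive structure, which rules this out.
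\end{remark}

\section{The Case C: Clusters}\label{S6}

In this section and the next, $\nu$ is a positive measure of mass $N^{O(1)}$, and $\Delta$ is $\nu$ minus Lebesgue measure on a set of the same mass. Put
\[
\theta=1/(20d^2),\qquad\Theta(s)=s^2\min(s,M^{1/2})^\theta.
\]

\begin{lemma}\label{L5}
Let $q_0$ be a cube of side $\ell\in[N^c,N]$ with $Z(q_0)\la1$. After omitting $\la M^{1/2}$ of them, the unit grid cubes $q$ in $q_0$ satisfy $\sum\Theta(\nu(q))\la\ell^d$.
\end{lemma}

\begin{proof}
Put $Z_0=1+Z(q_0)$. By Lemma~\ref{L1}, a subcube $q$ of side $\rho$ has $\nu(q)\lesssim\rho^d+Z(q)$, and unit cubes have mass $O(Z_0\ell)$. Lemma~\ref{L1}(iii) also gives, for $C\le J\le\ell^d$,
\begin{equation}\label{heavy}
\nu\{t\in q_0:\text{the mass within $cJ^{1/d}$ of $t$ is at least $J$}\}\lesssim Z_0\ell^d/J.
\end{equation}
Let $n_J$ count the unit cubes of mass in $[J,2J)$, for dyadic $J\ge1$. Then $n_JJ^2\lesssim Z_0\ell^d$. Put $Q=\min(J,M^{1/2})^\theta$. There are $O(\LL)$ values of $J$, so it suffices to show that
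\[
Q\ge\LL^3Z_0\quad\text{and}\quad n_JJ^2\ge\ell^d/Q\quad\text{imply}\quad n_J\le M^{1/2}.
\]

Put $k=Q^{10d}$ and $r=Q^{10d+6}$, so that $r=o(J^{1/d})$. By \eqref{heavy} with $Q^3J$ in place of $J$, at least half of the $n_J$ cubes have mass at most $Q^3J$ within distance $J^{1/d}$. Choose an $r$-separated set $\mathcal S$ of $\gtrsim n_J/Q^3$ of their centres. If $|\mathcal S|<k$ we are done, so suppose otherwise.

Take $t\in\mathcal S$ as origin and any unit vector $e$ as the $z$-direction. Let $\phi=\phi_0(y/r)\eta(z)$, where $\phi_0\ge0$ is a bump with $\phi_0(0)=2$, and $\eta=\eta_1-\eta_1*\beta$. Here $\eta_1\ge0$ is at least $1$ on $[-d,d]$, its Fourier transform is a bump, and $\widehat\beta(\lambda)$ is a bump in $Q^4\lambda$ equal to $1$ near $0$. Then
\[
\int\phi\dd\Delta\ge J-O(Q^{-4}Q^3J)-O(r^n)\ge J/2.
\]
The function $\KK\phi$ is $O(r^n)$, and is negligible unless $r|a|+|b|\lesssim Q^5$. By \eqref{inv}, the hyperplanes passing within $O(Q^5)$ of $t$, with normal within $O(Q^5/r)$ of $e$, have $|D|$-mass $\gtrsim Jr^{-n}$.

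Consider any $k$ points of $\mathcal S$, and let $t$ be one of them. The hyperplanes just attached to $(t,e)$ pass near none of the others, unless $e$ lies in a set of measure $O(kQ^5/r)=o(1)$. Fix two small caps of directions, centred at orthogonal vectors. In each, sum over $\gtrsim(r/Q^5)^n$ well separated admissible $e$, and then over the $k$ points. For each cap, the hyperplanes passing near these points have mass $\gtrsim kJQ^{-5n}$.

For $t\in\mathcal S$, let $\rho(t)$ be the least power of two such that $k$ points of $\mathcal S$ lie within $\rho(t)$ of $t$. For some $\rho$ there are $\gtrsim|\mathcal S|/(k\LL)$ points with $\rho(t)=\rho$ that are $\rho/2$-separated. Consider the balls of radius $2\rho$ about them. Two hyperplanes, one from each cap, both meet $O(\ell^{d-2})$ of these balls, and the hyperplanes meeting any of them have total mass $O(Z_0\ell)$. Hence
\[
\frac{|\mathcal S|}{k\LL}\,(kJQ^{-5n})^2\lesssim\ell^{d-2}(Z_0\ell)^2.
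\]
This gives $n_JJ^2\lesssim\ell^d/Q^5$, a contradiction.
\end{proof}

\section{The Case C: Ridge Functions}\label{S7}

Let $K\ge M$ and $w=K^p\le N^{2\gamma}$. A \emph{profile} is a banded function $g$ on $\Rr$, negligible outside $|u|\la w$, with $\|g\|_2^2\la w$. We measure its local periodicity by
\[
\iota(g)=\frac1{wK}\int_\Rr\sup_\xi\Bigl|\int_u^{u+K}g(v)\ee^{\ii\xi v}\dd v\Bigr|\dd u.
\]
Give the affine maps $h(u)=\alpha u+\beta$ the metric $w|\alpha-\alpha'|+|\beta-\beta'|$, and let $\mathcal N$ denote the number of unit balls needed to cover a set.

We use the following consequence of Tao's metric Balog--Szemer\'edi--Gowers theorem \cite[Theorem 6.10]{Ta}. Let $\cA$ be an $\varepsilon$-separated subset of a fixed compact set in $\mathrm{SL}_2(\Rr)$. Suppose that $h_1h_2^{-1}$ is within $\varepsilon$ of $h_3h_4^{-1}$ for at least $|\cA|^3/Q$ quadruples in $\cA$, where $Q\ge2$. Then some $\cA'\subset\cA$ has $|\cA'|\gtrsim Q^{-O(1)}|\cA|$, and for each fixed $k$ the set $(\cA'^{-1}\cA')^k$ is covered by $O_k(Q^{O_k(1)}|\cA|)$ balls of radius $\varepsilon$. We apply it with $\varepsilon=1/w$, viewing the maps $u\mapsto\alpha u+\beta/w$, $\alpha>0$, as triangular matrices.

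\begin{lemma}\label{L6}
Let $g,g_0$ be profiles with $\|g_0\|_\infty\la1$, and put $C(h)=\int g\cdot(g_0\circ h)$. If $|C(h)|\ga w$ on a set with $\mathcal N\ga w$, then $\iota(g)\ga1$.
\end{lemma}

\begin{proof}
Enlarging $w$ by a factor $\approx1$, we may assume that both profiles are negligible outside $[-w,w]$. The given maps have $|\alpha|$ comparable to $1$ and $|\beta|\lesssim w$. Reflecting $g_0$ if necessary, choose among them a $1$-separated set $\cA$ with $\alpha>0$ and $|\cA|\ga w$.

We have $C=\RR(g\otimes g_0)$. Localizing to a strip as in \eqref{loc} shows that $\int|C|^2\dd\alpha\dd\beta\la Rw$ over any ball of radius $R\ge1$. As $C$ has Lipschitz constant $\la w$, such a ball contains $\la R$ elements of $\cA$. In particular $|\cA|\approx w$. In the same way, the maps $s$ with $|\int(g_0\circ s)\overline{g_0}|\ga w$ form a set with $\mathcal N\la w$. By the Cauchy--Schwarz inequality, that set contains $hh'^{-1}$ for $\ga w^2$ pairs in $\cA$. A second application gives $\ga w^3$ quadruples for Tao's theorem. We obtain $\cA'\subset\cA$ with $|\cA'|\ga w$ such that $\cH=\cA'^{-1}\cA'$ satisfies $\mathcal N(\cH^{11})\la w$.

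Put $c(h,u)=K^{-1}\int_u^{u+K}g\cdot(g_0\circ h)$ and $\bar g(u)=K^{-1}\int_u^{u+K}|g|$. Then $|c(h,u)|\la\bar g(u)$, $\int\bar g^2\la w$, and $\int|c(h,u)|\dd u\ga w$ for $h\in\cA'$. So, for all $u$ in a set of measure $\ga w$, we have $\bar g(u)\la1$, and $|c(h,u)|\ga1$ for $\ga w$ maps $h\in\cA'$.

Two maps at distance $R$ satisfy $|h(u)-h'(u)|\le1$ on a subset of $[-2w,2w]$ of measure $O(w/(1+R))$. By the bound on balls, the mean number of such pairs in $\cA$ is $\la w$. Hence, for a set of $u$ of measure $\ga w$, we can select a set $\cA_u$ of $\ga w$ of the above maps with $1$-separated values $h(u)$. Fix such a $u$ and move the origin there. We shall find a large Fourier coefficient of $g$ on $[0,K]$.

Since $\cA_u\subset h_1\cH$ for any $h_1\in\cA'$, the pigeonhole principle shows that
\begin{equation}\label{orb}
\{h(0):h\in\cH^2\}\cap[-t,t]\text{ contains $\ga t$ separated points, for }1\le t\le w.
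\end{equation}
We claim that $\cH^{10}$ contains a set $\mathcal T$ of $\ga K$ maps with $|\alpha-1|\le1/K$ and with separated values $h(0)=O(K)$. Let $t_1$ be the infimum of $|h(0)|$ over those $h\in\cH^2$ with $|\alpha-1|>1/K$. If $t_1>K$, the claim follows from \eqref{orb}.

Otherwise take $h_0\in\cH^2$ with slope $1+\kappa$, where $|\kappa|>1/K$ and $|h_0(0)|\le t_1+1$. For $h\in\cH^2$ with slope $\alpha$, the commutator $h_0hh_0^{-1}h^{-1}$ is the translation by
\[
\kappa h(0)-(\alpha-1)h_0(0)=\kappa h(0)+O(t_1+1).
\]
Apply \eqref{orb} with $t$ comparable to $K/|\kappa|\le K^2$. This gives $\ga K/(t_1+1)$ translations of size $O(K)$, separated by a large multiple of $t_1+1$. By \eqref{orb} and the definition of $t_1$, there are $\ga t_1+1$ maps in $\cH^2$ with $|\alpha-1|\le1/K$ and separated values $|h(0)|\le t_1$. Composing the two families proves the claim.

Divide the $(\alpha,\beta)$-plane into cells of size $K^{-1}\times K$. Each $h\in\cA_u$ produces $\ga K$ separated elements $h\tau\in h_1\cH^{11}$, $\tau\in\mathcal T$, within $O(1)$ cells of $h$. So $\cA_u$ meets $\la w/K$ cells, and some cell contains $\ga K$ of its elements. Subdivide the slopes by a further factor $\approx1$. Since $\bar g(u)\la1$, we obtain one $\alpha$ such that
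\[
\Bigl|\int_0^Kg(v)g_0(\alpha v+\beta)\dd v\Bigr|\ga K
\]
for all $\beta$ in a set of measure $\ga K$ and diameter $O(K)$. Only an interval of length $O(K)$ in the domain of $g_0$ is involved. Plancherel's theorem gives $K^3\la K\|\widehat{g1_{[0,K]}}\|_\infty^2$. Integration over $u$ completes the proof.
\end{proof}

Let $\omega=\omega_0(\cdot/w)$, where $\omega_0\ge0$ is a non-zero bump. Given $m\ge1$, divide space into cubes $q$ of volume $m$, and put $f(q)=\nu(q)/m$.

\begin{lemma}\label{L7}
Suppose that $\nu-\Delta$ is Lebesgue measure on $[-Mw,Mw]^d$, and that

\textup{(a)} for $w\le\rho\le Mw$, the mean of $\Theta(f)$ over $[-\rho,\rho]^d$ is $\la1$;

\textup{(b)} $Z([-w,w]^d)\la m$;

\textup{(c)} there are $\ga m$ real profiles $g_j$, with $cm^{-1/n}$-separated slopes $|\alpha_j|\lesssim1$, such that $G_j=g_j(z-\alpha_j\cdot y)$ satisfies $\int\omega G_j\dd\nu\ga w^d$.

\noindent If $m\approx1$ exceeds a sufficiently large power of $\LL$, depending on the implied constants here, then $\iota(g_j)\ga1$ for some $j$.
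\end{lemma}

\begin{proof}
At first, implied constants are independent of $m$. Let $\nu_2$ be the part of $\nu$ on the cubes with $f>m^{1/4}$, and let $\nu_1=\nu-\nu_2$. By (a), any function $\Xi$ satisfies
\begin{equation}\label{nu2}
\int\omega|\Xi|\dd\nu_2\la m^{1/2-\theta/8}w^{d/2}\|(\omega\Xi)^*\|_2.
\end{equation}
The functions $\omega G_j$ have disjoint spectra up to negligible errors. So $G=\sum G_j$ satisfies $\|(\omega G)^*\|_2^2\la mw^d$. By (c) and \eqref{nu2}, $\int\omega G\dd\nu_1\ga mw^d$, and hence $\int\omega G^2\dd\nu_1\ga m^2w^d$. A slab of unit thickness has $\omega\nu_1$-mass $O(m^{1/4+1/d}w^n)$, so the diagonal terms contribute $\la m^{7/4}w^d$.

To treat $\nu_2$, put $\Xi^2=\sum_{j\ne k}G_j^2G_k^2$. At a point where $|G_1|$ is the largest term, let $S^2=\sum_{j\ge2}G_j^2$. Then
\[
\sum_{j\ne k}G_jG_k\ge-2|G_1|\Bigl|\sum_{j\ge2}G_j\Bigr|-S^2\ge-C\sqrt m\,|G_1|S\ge-C\sqrt m\,\Xi.
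\]
By transversality, $\|(\omega\Xi)^*\|_2^2\la w^d\sum_{j\ne k}|\alpha_j-\alpha_k|^{-1}\la m^2w^d$. By \eqref{nu2}, the negative contribution of $\nu_2$ is $\la m^{2-\theta/8}w^d$. Thus some $j\ne k$ satisfy $\int\omega G_jG_k\dd\nu\ga w^d$. From now on, constants may depend on $m$.

Let $g^\flat$ be the convolution of $g_k1_{|g_k|\le Q}$ with a banded kernel reproducing $g_k$. The remainder $g^\sharp=g_k-g^\flat$ has $\|g^\sharp\|_1\la w/Q$ and $\|g^\sharp\|_2^2\la w$. Splitting $\nu$ at $f=Q^{1/2}$ shows that it contributes $\la(Q^{-1/2}+Q^{-\theta/4})w^d$. So we may replace $g_k$ by $g^\flat$, for some $Q\approx1$.

Make a linear change of variables, of distortion $\approx1$, so that the arguments of $G_j$ and $G_k$ become $y_1$ and $z$. Write $y=(y_1,y'')$ and $a=(a_1,a'')$. Express $\omega$ as a smooth function times a tensor product of non-negative band-limited cutoffs at a scale $\approx w$. Expand the first factor in a Fourier integral, and select one frequency, of size $\la1/w$. We obtain
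\[
\phi=g(y_1)\omega_1(y'')g_1(z),\qquad\Bigl|\int\phi\dd\Delta\Bigr|\ga w^d.
\]
Here $g$ and $g_1$ are $g_j$ and $g^\flat$ times modulated cutoffs, and $\omega_1$ has spectrum in a ball of radius $\la1/w$. The Lebesgue part is negligible because $g_1$ is banded. Note that $\iota(g)\la\iota(g_j)+K/w$.

With $g_0=|\partial|^n\partial g_1$ and $C$ as in Lemma~\ref{L6}, the function $\KK\phi$ is a constant times
\[
\int\omega_1(y'')C(a_1,b+a''\cdot y'')\dd y''.
\]
It is $\la w^n$, and is negligible outside $\mathcal U=\{|a_1|\lesssim1,\ |a''|\la1/w,\ |b|\la w\}$. As with $X$ in Section~\ref{S4}, we may replace $D$ in \eqref{inv} by a convolution
\[
Y(x)=\int\chi_0(y/w_1)\psi_0(z-a\cdot y-b)\dd\Delta,
\]
where $\chi_0$ is a bump, $\psi_0$ is banded and $w_1\approx w$. By (b), $\int_{\mathcal U}|Y|\la w$. By (a) and Plancherel's theorem, $\int_{\mathcal U}|Y|^2\la w^d$.

The first bound shows that $\int|Y|\ga w$ over a set where $|\KK\phi|\ga w^n$. The second shows that this set has measure $\ga w^{2-d}$. For some $a''$, its section in the $(a_1,b)$-plane has area $\ga1$. Each point of the section lies within distance $\la1$ of a point where $|C|\ga w$. Unit balls have area $O(1/w)$, so Lemma~\ref{L6} applies.
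\end{proof}

\section{The Case C: Conclusion}\label{S8}

We now prove Lemma~\ref{L4}. Suppose that the exceptional family $E'$ has $\ga P$ members. Put $w=K^p$, and use the word fan only for $i$-fans of shape $w\times K$. The members of $E'$ in a $K\times K$ block form a set $F\subset\Zz^2$. Its \emph{energy} is the number of solutions of $x_1+x_2=x_3+x_4$ in $F$. Let $\kappa^4K^3$ be the largest such energy.

\subsection*{Some block has large energy}
We show that $\kappa\ga1$, working in rescaled coordinates. The set $\EE$ fills a proportion $\ga1$ of each box. Passing to a subfamily, we may therefore represent the boxes of $E'$ by points of $\EE$ that are congruent modulo $s_0\Zz^d$.

Divide $\Omega$ into grid cubes of side $L$, called \emph{sectors}. There are $\approx P/L$ of them. By \eqref{car}, each contains $\la L$ points of $E'$ and $\la L/w$ fans. To the sector with centre $(a^0,b^0)$ attach the coordinates $(Ly,z-a^0\cdot y-b^0)$, with the measures normalized so that the Lebesgue part has density $1$. By Lemma~\ref{L1}(ii), a proportion $\ga1$ of the sectors are \emph{good}: they contain $\ga L$ points of $E'$, and $Z([-CL,CL]^d)\la1$ in these coordinates.

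Apply Lemma~\ref{L5} to a good sector $s$. Delete the points of $E'$ whose hyperplanes pass within $\LL^4$ of an omitted cube meeting the support of $\chi$. There $y_i\ge\frac14$, so in each fan one cube confines $a_i$ to an interval of length $\la K$. By \eqref{car} we lose only $\la M^{1/2}KL/w\le L/M$ points. Put
\[
F_s=\mathrm{Re}\sum_{x\in E'\cap s}c_x\chi(y)\psi_1(z-a\cdot y-b),\qquad c_x=\overline{X(x)}/|X(x)|.
\]
This is negligible on the omitted cubes. In the sector's coordinates, $\int F_s\dd\nu\ga L^d$, and $\|F_s^*\|_2^2\la L^d$ by \eqref{syn}.

Let $\Lambda\approx1$ be a large integer and $m=\Lambda^n$. Until Lemma~\ref{L7} is invoked, constants do not depend on $\Lambda$. By Lemma~\ref{L1}(ii) we can find a cube of $\Lambda^d$ sectors, a proportion $\ga1$ of them good, such that $Z([-C\Lambda L,C\Lambda L]^d)\la m$ in the analogous coordinates with $\Lambda L$ for $L$. In these coordinates consider the \emph{windows} $\omega_\tau=\omega(\cdot-\tau)$.

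For a good sector $s$, the windows on which $F_s$ is not negligible have centres in a slab $\Pi_s$ of thickness comparable to $L$. The mean of $w^{-d}\int\omega_\tau F_s\dd\nu$ over $\Pi_s$ is $\ga1$. Split the unit cubes of the sector's coordinates according to whether their mass exceeds $Q\approx1$. By Lemma~\ref{L5} and the Cauchy--Schwarz inequality, a subset of $\Pi_s$ of relative measure $\beta$ contributes $\la(\beta Q^2+Q^{-\theta})^{1/2}$ to this mean. Hence $\int\omega_\tau F_s\dd\nu\ga w^d$ for a proportion $\ga1$ of $\tau\in\Pi_s$.

On a window, the part of $F_s$ coming from one fan is a ridge function of the kind in Lemma~\ref{L7}(c), up to an error $\la w^3/L\le N^{-c}$. Its slope is that of any point of the fan. Its profile is a translate of
\[
g_y(u)=\chi(y)\,\mathrm{Re}\sum_xc_x\psi_1(u-a\cdot y-b),
\]
summed over the fan, where $y$ is the rescaled position of $\tau$. By \eqref{syn}, $\int\|g_y\|_2^2\dd y\la w$.

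Let $g_{y,F}$ be the part of $g_y$ coming from one $K\times K$ block. The substitution $(y,\lambda)\mapsto(\lambda y,\lambda)$ shows that $\int\|\widehat{g_{y,F}}\|_4^4\dd y\lesssim\kappa^4K^3$. By H\"older's inequality, every Fourier integral of $g_{y,F}$ over an interval of length $K$ is $O(K^{1/4}\|\widehat{g_{y,F}}\|_4)$. There are $w/K$ blocks in the fan, and each $g_{y,F}$ is negligible outside an interval of length $\la K$. Hence $\int\iota(g_y)\dd y\la\kappa$.

A fan contributes non-negligibly to a proportion $\la w/L$ of the windows in $\Pi_s$. So the sum of $1+\|g_y\|_2^2/w+\iota(g_y)/\kappa$ over the contributing fans has mean $\la1$. The mean of $w^{-d}\int\omega_\tau\dd\nu$ is also $\la1$, by Lemma~\ref{L1}(i). By Markov's inequality, for a proportion $\ga1$ of $\tau\in\Pi_s$, a single fan supplies a profile $g$ with $\iota(g)\la\kappa$ whose ridge function has integral $\ga w^d$ against $\omega_\tau\nu$.

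Each $\tau$ lies in $O(1)$ of the slabs $\Pi_s$ with a given $a^0$. Counting pairs $(s,\tau)$ shows that a proportion $\ga1$ of all windows receive such profiles from $\ga m$ sectors with separated slopes. These windows satisfy condition (c) of Lemma~\ref{L7}, and their $M$-fold enlargements lie in $B$.

Condition (b) holds for most of them by Lemma~\ref{L1}(iii). For (a), dilate by $m^{-1/d}$, divide $\nu$ by $m$, and apply Lemma~\ref{L5} to the large cube. Then use Markov's inequality for each dyadic $\rho$, noting that only a proportion $N^{-c}$ of the windows lie near an omitted cube. For large $\Lambda$, Lemma~\ref{L7} now gives $\kappa\ga1$.

\subsection*{Large energy allows few rough scales}
Take $F$ with energy $\ga K^3$. By \eqref{car}, $|F|\la K$. The Balog--Szemer\'edi--Gowers theorem \cite[Section 2.5]{TV} gives $F_1\subset F$ with $|F_1|\ga K$ and $|F_1+F_1|\la K$.

Sanders \cite[Theorem 1.4]{Sa} proves the following. If $F_1\subset\Zz^2$ and $|F_1+F_1|\le Q|F_1|$, then $F_1$ is covered by $\ee^r$ translates of a set $\pi(\cC\cap\Zz^r)$ of size at most $\ee^r|F_1|$. Here $r=O(\log^{3+o(1)}Q)$, $\cC\subset\Rr^r$ is a symmetric convex body, and $\pi=(\pi_1,\pi_2)$ is linear with $\pi(\Zz^r)\subset\Zz^2$.

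In our case $r\le(\log\LL)^4$, so $r^{O(r)}=M^{o(1)}$. Write $\sim$ for equality up to a factor $M^{o(1)}$. One translate meets $F$ in a set $F'$ with $|F'|\sim K$. Put
\[
\cC(s,t)=\{v\in2\cC:|\pi_1v|\le s,\ |\pi_2v|\le t\},\qquad q(s,t)=|\pi(\cC(s,t)\cap\Zz^r)|.
\]
We use two standard facts \cite[Chapter 3]{TV}. The lattice points of a bounded dilate of a symmetric convex body are covered by $\ee^{O(r)}$ translates of those of the body. If the lattice points of the body span, their number is its volume divided by the covolume, up to a factor $r^{O(r)}$.

Let $s,t\le K$ be powers of $M$. An $s\times t$ block contains at most $q(s,t)$ points of $F'$. Adding $\pi(\cC(s,t)\cap\Zz^r)$ to points of $F'$ in separated blocks shows that $F'$ meets at most $M^{o(1)}K/q(s,t)$ blocks. Also, the whole $K\times K$ block contains $\la K$ members of $E_\kk$. So, for all but a proportion $\LL^{-3}$ of the points of $F'$, the $s\times t$ block of the point contains $\sim q(s,t)$ members of $E_\kk$. Choose a box $I\in F'$ for which this holds for all $s,t$.

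By \eqref{car}, $q(s,t)\le M^{o(1)}\max(s,t)$. Each rough scale $K'$ of $I$ with $K'^p\le K$ satisfies
\begin{equation}\label{rough}
q(K'^p,K')\sim K'^p,\qquad q(K'^p,K'/M)\le K'^pM^{-1/2+o(1)}.
\end{equation}
There are more than $m_0\ge2(r+1)$ such scales, and the span of $\cC(K'^p,K')\cap\Zz^r$ increases with $K'$. So three of them, $K_0<K_1<K_2$, give the same span $V$.

By the first standard fact, $|\cC(s,t)\cap\Zz^r|\sim q(s,t)\,|\ker\pi\cap2\cC\cap\Zz^r|$. By the second, for all $(s,t)$ between $(K_0^p,K_0)$ and $(K_2^p,K_2)$,
\begin{equation}\label{vol}
q(s,t)\sim c_V\,\mathrm{vol}_V(V\cap\cC(s,t)),
\end{equation}
where $c_V$ is independent of $s,t$.

Since $q(K_2^p/M,K_2)<q(K_2^p,K_2)$, some $v\in V\cap\cC(K_2^p,K_2)$ has $|\pi_1v|>K_2^p/M$. Shrink $v$ until $|\pi_1v|=K_1^p$. As $p\ge3$, we then have
\[
|\pi_2v|\le MK_1^p/K_2^{p-1}\le K_1/M.
\]
So $\cC(K_1^p,K_1/M)$ contains both $v$ and $\cC(K_0^p,K_0)$. By convexity it contains $\gtrsim(K_1/K_0)^p$ disjoint translates of $\frac12(V\cap\cC(K_0^p,K_0))$ within $V$. By \eqref{vol} and \eqref{rough} for $K_0$, we get $q(K_1^p,K_1/M)\ge K_1^pM^{-o(1)}$. This contradicts \eqref{rough} for $K_1$.

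Lemma~\ref{L4} is proved, and with it Theorems \ref{T2} and \ref{T1}.

\end{document}
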